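# Direct images in non-archimedean Arakelov theory: the rigid analytic case

Claude

*Autonomous unpublished manuscript*

We construct direct images of metrized vector bundles, and analytic torsion currents, for every proper morphism of smooth, quasi-compact, separated rigid analytic spaces over an arbitrary non-archimedean field. We prove Riemann-Roch-Grothendieck theorems for them, and we show that the morphisms whose analytic torsion is always smooth are exactly the flat ones.

In the theory of Bloch, Gillet and Soulé [BGS], a metric on a bundle over a variety $X$ is an extension of the bundle to a model of $X$, and a current is a compatible family of cycle classes on the special fibers of all models. Gillet and Soulé [GS] formed a Grothendieck group $\check K_0(X)$ out of metrized bundles and currents, with a subgroup $\widehat K_0(X)$ where the currents are smooth. Their main theorem attaches to $f:X\to Y$, and to a metric on $Tf$, a direct image on $\check K_0$ which satisfies a Riemann-Roch formula.

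That theorem has three hypotheses: the valuation is discrete, the varieties are projective, and resolution of singularities holds for their models. They enter the very definition of the torsion, which uses tangent complexes of maps between regular models. Regular models are still assumed in recent work on this theory ([Du], [Ga]). Over a field such as $\mathbb C_p$, however, models are not noetherian, and a model of a non-algebraic space comes with no embedding into a smooth one.

We remove all three hypotheses. For a proper morphism $f$ and metrics on $E$, $Rf_*E$ and $Tf$, we define a current $\theta$ such that
$$dd^c\theta=f_*\big(\mathrm{ch}(\overline E)\,\mathrm{Td}(\overline{Tf})\big)-\mathrm{ch}(\overline{Rf_*E}).$$
It yields a direct image on $\check K_0$ with the anomaly, projection and composition formulae. For projective varieties over any non-archimedean field, Riemann-Roch holds in arithmetic Chow groups (Th. 1). Under the hypotheses of [GS] we recover the torsion defined there (Prop. 7). Gillet and Soulé also showed that flat maps preserve $\widehat K_0$. We prove this in general, together with its converse (Th. 2).

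The idea is to replace the structure sheaf of a regular model by a "fundamental class" $\mu$, which exists on every model. It is the unique solution of an equation expressing the Lefschetz formula for the cyclic permutation of $X^\ell$. This equation can be solved because vertical cycles never have the top Adams weight.

The use of cyclic permutations to prove Riemann-Roch is due to Nori [N]. See also [K], [BMTW], and [R], where it gives a canonical isomorphism in degree one. Vertical cycles over non-discrete valuation rings are due to Gubler [Gu], and Adams operations on coherent sheaves to Soulé [So]. Making coherent sheaves perfect by blowing up is a known device ([KS], [Da]). Andreychev [An] proved a cohomological Riemann-Roch theorem for adic spaces, which involves no metrics. Complex analogs of our results are in [BK] and [BSW].

Two limitations remain. For non-algebraic spaces, Riemann-Roch is proved as an identity of currents, and we define no arithmetic Chow groups for them. Also, although our construction involves no choice once $\ell$ is fixed as in 2.1, we do not characterize $\theta$ by axioms in general.

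Section 1 treats vertical cycles and lattices. The fundamental class is constructed in §2 and used in §3 to define secondary classes. Section 4 deals with arithmetic Chow groups, and §5 with direct images.

## 1. Vertical cycles and lattices

**1.1.** Let $K$ be a field, complete for a non-trivial valuation $v:K^*\to\mathbb R$, with valuation ring $\Lambda$, maximal ideal $\mathfrak m$ and residue field $k$. Put $\Gamma=v(K^*)\otimes\mathbb Q$. Rigid spaces over $K$ and formal schemes over $\Lambda$ are quasi-compact and separated, and the latter are topologically of finite presentation. A *manifold* is a smooth rigid space of pure dimension. A *model* of $X$ is a flat formal scheme $\mathfrak X$ with generic fiber $X$. Its special fiber is $\mathfrak X_0$.

We use the following facts freely ([BL], [A], [Te]).

a) The models of $X$ form a cofiltered system in which admissible blow-ups are cofinal. Morphisms extend to suitable models, and a map of models is proper if and only if its generic fiber is. Every closed point of $\mathfrak X_0$ is the specialization of a point of $X$. If $X$ has pure dimension $d$, so has $\mathfrak X_0$.

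b) The sheaf $\mathcal O_{\mathfrak X}$ is coherent, and so is the $\Lambda$-torsion of a coherent sheaf. Coherent sheaves on $X$ are coherent sheaves on $\mathfrak X$ modulo torsion sheaves. Proper direct images preserve coherence. Coherent sheaves on projective models are algebraic.

c) A map of models with flat generic fiber becomes flat after an admissible blow-up of the target and passage to the strict transform.

All functors are derived, and $D^b$ denotes complexes with bounded coherent cohomology. The projection, Künneth and Tor-independent base change formulae hold for proper maps, as one checks modulo an element of $\mathfrak m$. The *join* of two models is the smallest model dominating both.

A complex, or an effective Cartier divisor, is *vertical* if its generic fiber is zero. The support of a vertical divisor on a model of a manifold is a union of components of $\mathfrak X_0$. Indeed, if a local equation $t$ is a unit at the generic points of an affine open set, then $|t|=1$ on the Shilov boundary ([Be], 2.4.4). So $t^{-1}$ is integral and $t$ is a unit.

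**1.2.** For $0\ne a\in\mathfrak m$, call a coherent sheaf *$a$-flat* if it is killed by $a$ and flat over $\Lambda/a$.

**Lemma 1.** *Every vertical coherent sheaf $M$ has a filtration $M=a_0M\supset\dots\supset a_rM=0$, with $a_0=1$, such that $a_iM/a_{i+1}M$ is $(a_{i+1}/a_i)$-flat.*

*Proof.* Such a sequence can be refined, so the question is local. Suppose $\varpi M=0\ne M$. The ring $\Lambda/\varpi^2$ is a filtered union of artinian local subrings, and $M=M_A\otimes_A\Lambda/\varpi^2$ for one of them. Present $M_A$ by a map of free $A$-modules with entries in the maximal ideal. These entries and $\varpi^2$ generate a principal ideal $(b)$ of $\Lambda$. For $c\mid\varpi^2$, the module $M/cM$ is $c$-flat if and only if $c\mid b$. In particular $b\mid\varpi$.

The surjection $M\otimes k\to bM\otimes k$ is not injective. Otherwise, choose $c\in\mathfrak m$ dividing $b$ such that $bM/bcM$ is $c$-flat. Then $M/cM\to bM/bcM$ is bijective, so $M/bcM$ is $bc$-flat by the local criterion of flatness, a contradiction. Now replace $M$ by $bM$ and repeat. The process stops because $M\otimes k$ is noetherian. q.e.d.

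For a closed subset $S$ of a formal scheme, let $V(S)$ be the Grothendieck group, tensored with $\mathbb Q$, of vertical coherent sheaves supported on $S$. When a finite group $C$ acts, $V^C(S)$ is its equivariant analog.

**Proposition 1.** *There is an isomorphism $G_0(C,S)\otimes\Gamma\to V^C(S)$ sending $[N\otimes k]\otimes v(a)$ to $[N]$ when $N$ is $a$-flat. It commutes with proper direct images, flat inverse images and products by perfect complexes.*

*Proof.* Since $k=\varinjlim\Lambda/a$, sheaves and short exact sequences over $k$ lift to $a$-flat ones for $v(a)$ small, uniquely up to decreasing $v(a)$. (If $v$ is discrete, take a uniformizer.) An $ab$-flat sheaf satisfies $[N]=[N/aN]+[N/bN]$. This defines the map, which is onto by Lemma 1. A complex in $D^b$ of finite Tor-dimension over $\Lambda/a$ acquires flat cohomology when $v(a)$ is decreased, and the compatibilities follow.

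Suppose $\sum n_i[N_i]=0$, with $N_i$ $a_i$-flat and $n_i\in\mathbb Z$. A multiple of this relation follows from finitely many exact sequences on a finitely presented $\Lambda/\varpi$-scheme with underlying space $S$. Filter all their terms by Lemma 1.

These data descend to every large enough noetherian local subring $A$ dominated by $\Lambda$. For flatness this is standard. For exactness, note that an iterated extension of sheaves flat over rings $A/b$, $b\neq0$, has no higher Tor with torsion-free $A$-modules. So the kernel of a surjection onto it commutes with extension of scalars to any domain containing $A$. By induction, exactness descends, and it persists over any such domain.

Let $A'$ be a discrete valuation ring dominating $A$, with valuation $v'$ and residue field $k'$. Dévissage over $A'$ gives $\sum n_iv'(a_i)[N_i\otimes k']=0$. Extension of the ground field is injective on $G_0\otimes\mathbb Q$, so the same relation holds rationally over $k$. Let $\varphi$ be a linear form on $G_0(C,S)_{\mathbb Q}$ with integral values $\varphi_i$ on the $[N_i\otimes k]$, and put $c=\prod a_i^{n_i\varphi_i}$. We have shown that $v'(c)=0$. If $v(c)\ne0$, we could have chosen $A$ with $c$ or $c^{-1}$ in its maximal ideal. Hence $v(c)=0$ for all $\varphi$, which proves injectivity. q.e.d.

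By the Riemann-Roch theorem for schemes over $k$ ([Fu], 18.3) we identify $V(S)$ with $\mathrm{CH}_*(S)\otimes\Gamma$. A perfect complex then acts by its Chern character. The *currents* on a manifold $X$ of dimension $d$ are the elements of
$$\widetilde D(X)=\varprojlim V(\mathfrak X)=\bigoplus_p\widetilde D^{pp}(X),\qquad \widetilde D^{pp}(X)=\varprojlim\big(\mathrm{CH}_{d-p}(\mathfrak X_0)\otimes\Gamma\big).$$
The cycle $[D]$ of a vertical divisor is the $d$-dimensional part of $[\mathcal O_D]$. It has positive multiplicity along each component of $|D|$.

**1.3.** A *lattice* of $F\in D^b(X)$ is a complex $\mathcal F\in D^b(\mathfrak X)$ with an identification of its generic fiber with $F$. Morphisms between generic fibers extend after multiplication by some $a\ne0$ in $\Lambda$. Taking cones, we see that lattices exist.

Given two lattices, choose $u:\mathcal F'\to\mathcal F$ inducing multiplication by $a$, and form the formal difference of vertical complexes
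$$\langle\mathcal F:\mathcal F'\rangle=\mathrm{cone}(u)-\mathrm{cone}(a:\mathcal F'\to\mathcal F').$$
Its class $[\mathcal F:\mathcal F']\in V(\mathfrak X)$ is independent of $(u,a)$, satisfies the cocycle relation, and is the alternating sum of the corresponding classes for the cohomology sheaves. By the long exact sequence, it is additive for two distinguished triangles with the same generic fiber.

A *virtual lattice* of $F$ is a sum $\mathcal F+y$, with $y\in V(\mathfrak X)$, subject to $\mathcal F=\mathcal F'+[\mathcal F:\mathcal F']$. Virtual lattices form a torsor under $V(\mathfrak X)$. Those of $0$ are the elements of $V(\mathfrak X)$, and we identify those of $F$ with those of $\bigoplus H^i(F)[-i]$. Virtual lattices of the outer terms of a distinguished triangle add up to one of the middle term.

Proper direct images, flat inverse images and products by perfect complexes extend to virtual lattices, compatibly with these sums. They satisfy the projection and base change formulae. A *lattice current* of $F$ is a family of virtual lattices on all models, compatible with direct images.

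**1.4.** A *metric* on $E\in D^b(X)$ is a perfect lattice on some model, identified with its inverse images on higher models.

**Lemma 2.** *Let $X$ be a manifold and $\mathcal F$ a lattice of $E$. Then $E$ has a metric supported above the support of $\mathcal F$, which is equivariant if $\mathcal F$ is. If $E$ is a bundle and $\mathcal F$ a sheaf, one can take a locally free quotient of an inverse image of $\mathcal F$.*

*Proof.* We may assume that $E$ has constant rank. Take $n$ large. For a local free resolution $\mathcal L^\bullet$ of $\mathcal F$, the sheaf $\mathcal K=\mathrm{coker}(\mathcal L^{-n-1}\to\mathcal L^{-n})$ is generically locally free, say of rank $r$. Its $r$-th Fitting ideal is open and independent of the resolution. After the blow-up $\pi$ of this ideal, the ordinary inverse image of $\mathcal K$ modulo torsion is locally free ([RG], 5.4.3). Hence $\tau_{>-n}\pi^*\mathcal F$ is perfect. For the last assertion use the Fitting ideal of $\mathcal F$. q.e.d.

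Let $g:\mathfrak Z\to\mathfrak Y$ be a flat map of models, for instance the identity. Call $\mathcal H\in D^b(\mathfrak Z)$ *relatively perfect* if it has finite Tor-dimension over $\mathfrak Y$. For a virtual lattice $\lambda$ on a model $\mathfrak Y'$ above $\mathfrak Y$, we get a virtual lattice $\mathcal H\lambda=\mathcal H\otimes g^*\lambda$ on $\mathfrak Z\times_{\mathfrak Y}\mathfrak Y'$.

**Lemma 3.** *Let $\mathcal H',\mathcal H,\mathcal H''$ be relatively perfect lattices of the terms of a distinguished triangle. There is a combination $\kappa$ of relatively perfect vertical complexes such that, for all $\mathfrak Y'$ and $\lambda$,*
$$\mathcal H'\lambda+\mathcal H''\lambda-\mathcal H\lambda=\kappa\lambda.\tag{1}$$
*Similarly, if $\mathcal H_i$ are relatively perfect lattices of the cohomology sheaves of the generic fiber of $\mathcal H$, then $\mathcal H\lambda-(\bigoplus\mathcal H_i[-i])\lambda$ is of the form $\kappa\lambda$.*

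*Proof.* Rescale $\mathcal H''$ to a lattice $\mathcal H''_1$ for which the connecting map extends. A shift of its cone is a relatively perfect lattice $\mathcal H_1$ of the middle term. Take $\kappa=\langle\mathcal H'':\mathcal H''_1\rangle+\langle\mathcal H_1:\mathcal H\rangle$. The second assertion follows by applying this construction to successive truncations. q.e.d.

A vertical perfect complex, or a $\mathbb Q$-linear combination of such, will be called a *test complex*.

## 2. The fundamental class

**2.1.** Let $\ell$ be the smallest prime invertible in $k$. Let $C=\langle\sigma\rangle$ be cyclic of order $\ell$, acting on $\ell$-fold products by permutation, and let $\rho$ be its augmentation representation. When $\ell=3$ we assume, until 2.5, that $K$ contains the cube roots of unity. We identify them with the complex ones and adjoin these to our coefficients.

For a formal scheme $\mathfrak W$ with an action of $C$, put $U(\mathfrak W)=V^C(\mathfrak W)\otimes_{R(C)}\mathbb Q(e^{2\pi i/\ell})$, where $R(C)$ acts by the trace of $\sigma$. Complexes induced from the trivial group vanish in $U$. Equivariant virtual lattices are taken to be torsors under $U$.

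For separated $k$-schemes of finite type, the direct image from the fixed scheme is bijective on equivariant $G_0$ localized in this way ([Th], Th. 2.1). By Proposition 1 we get $U(\mathfrak W)=V(\mathfrak W^C)$, and likewise with supports.

An equivariant perfect complex $w$ acts on this group through $\mathrm{tr}(w)$, the sum of the eigenspaces of $w|_{\mathfrak W^C}$ weighted by their eigenvalues. We say that $w$ is *elliptic* if the rank of $\mathrm{tr}(w)$ vanishes nowhere on $\mathfrak W^C$. It then acts invertibly, and its inverse images by equivariant maps are elliptic.

For a bundle $\Omega$ of rank $r$ put $b(\Omega)=\bigoplus\wedge^i(\Omega\otimes\rho)[i]$. If $x_j$ are the Chern roots of $\Omega^\vee$, it acts as $\prod(1-e^{-\ell x_j})/(1-e^{-x_j})$. Writing $\Psi$ for multiplication by $\ell^p$ in degree $p$, we get
$$\Psi\,\mathrm{Td}(\Omega^\vee)=\ell^r\,b(\Omega)^{-1}\,\mathrm{Td}(\Omega^\vee).\tag{2}$$

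For a complex $\mathcal F$ on a model $\mathfrak X$, let $P\mathcal F=\mathcal F^{\boxtimes\ell}$, an equivariant complex on $\mathfrak X^\ell$. Let $\psi$ be multiplication by $\ell^{1-j}$ on $\mathrm{CH}_j(S)\otimes\Gamma$.

**Lemma 4.** *If $M$ is vertical and supported on $S$, then $[PM]=\psi[M]$ in $U(S^\ell)=V(S)$. For two lattices, $[P\mathcal F:P\mathcal F']=\psi[\mathcal F:\mathcal F']$.*

*Proof.* If $u$ has cone $M$, the cone of $Pu$ is filtered by $PM$ and by induced complexes, each having $M$ as a factor. So $[PM]$ is additive in $M$, and the second assertion follows from the first.

The same argument shows that $N\mapsto[N^{\boxtimes\ell}]$, formed over $k$, defines an endomorphism of $G_0(S)_{\mathbb Q}$ commuting with proper direct images. It is $\ell^{-j}$ on $\mathrm{CH}_j$. Indeed, by extension of $k$ and alterations [dJ], it suffices to test this on $\mathcal O_Z$ with $Z$ smooth and quasi-projective. The self-intersection formula gives $[\mathcal O_{Z^\ell}]=b(\Omega_Z)^{-1}$, and we apply (2).

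Finally, let $M$ be $a$-flat. The cohomology sheaves of $PM$ are the products of $\wedge^i\rho$ with the external power of $M$ over $\Lambda/a$. Since $\det(1-\sigma\mid\rho)=\ell$, we get $[PM]=\ell\,[(M\otimes k)^{\boxtimes\ell}]\otimes v(a)$. q.e.d.

We can therefore define $P(\mathcal F+y)=P\mathcal F+\psi y$. This operation commutes with proper direct images, flat inverse images and products by perfect complexes, since it does so on complexes. When $\mathcal E$ is perfect, $P\mathcal E$ acts on $V(\mathfrak X)$ as $\psi^\ell\mathcal E:=\mathrm{tr}(\mathcal E^{\otimes\ell})$. In particular $\mathrm{ch}(\psi^\ell\mathcal E)=\Psi\,\mathrm{ch}(\mathcal E)$.

**2.2.** Let $\pi:\mathfrak W\to\mathfrak V$ be a map between equivariant models of the same space. Let $N$ be a virtual lattice of $\mathcal O$ on $\mathfrak V$, let $w$ be elliptic on $\mathfrak W$, and let $L$ be a virtual lattice on $\mathfrak W$ of the generic fiber of $w$. The quotient $L/w$ has no meaning, but we can define
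$$\{N-L/w\}:=(N-\pi_*M)+\pi_*\,w^{-1}(wM-L)\ \in U(\mathfrak V),\tag{3}$$
where $M$ is any virtual lattice of $\mathcal O$ on $\mathfrak W$.

This does not depend on $M$. It is unchanged if $L$ is pushed down to an intermediate model carrying $w$. It commutes with direct images to lower models and with flat base change. For two pairs $(w_1,L_1)$ and $(w_2,L_2)$, multiplying by $w_1w_2$ shows that
$$\{N-L_1/w_1\}-\{N-L_2/w_2\}=\pi_*\,(w_1w_2)^{-1}(w_1L_2-w_2L_1).\tag{4}$$

**2.3.** Let $X$ be a manifold of dimension $d$, and $\Delta:X\to X^\ell$ the diagonal.

**Lemma 5.** *The sheaf $\Delta_*\mathcal O_X$ has an elliptic metric.*

*Proof.* Let $w_0$ be an equivariant metric on a model $\mathfrak W$. The rank of $\mathrm{tr}(w_0)$ is $\ell^d$ on the connected components of $\mathfrak W^C$ with non-empty generic fiber. The union of the other components is defined by an open invariant ideal. Blow it up, and let $D$ be the exceptional divisor.

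The ideal of a fixed scheme is locally generated by eigenfunctions with eigenvalue $\ne1$. So $\sigma$ acts non-trivially on $\mathcal O(-D)$ at each fixed point of $D$, and $\mathrm{tr}(\mathcal O_D)$ has non-zero rank there. Take $w=w_0\oplus\mathcal O_D^{\,m}$ with $m$ large. q.e.d.

**2.4.** Fix a locally free metric $h$ on $TX$, with dual $\Omega$, and put $b=b(\Omega)$ and $\mathrm{Td}=\mathrm{Td}(h)$. Choose $w$ as in Lemma 5, on a model $\mathfrak W^0$. Call a model $\mathfrak X$ *high* if it carries $h$ and $\Delta$ extends to $\mathfrak X\to\mathfrak W^0$. Then $\Delta$ lifts to the join of $\mathfrak W^0$ and $\mathfrak X^\ell$.

The cohomology sheaves of $\Delta^*\Delta_*\mathcal O_X$ are the $\wedge^i(\Omega_X\otimes\rho)$. Lemma 3 gives an equivariant test complex $\xi_w$ on $\mathfrak X$ such that
$$(\Delta^*w)\lambda-b\lambda=\xi_w\lambda\tag{5}$$
for all $\lambda$. In particular $w=b+\xi_w$ as operators on $V(\mathfrak X)$. The *defect* of a virtual lattice $\nu$ of $\mathcal O_X$ on $\mathfrak X$ is
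$$e(\nu)=\{P\nu-\Delta_*\nu/w\}-(bw)^{-1}\xi_w\nu\ \in U(\mathfrak X^\ell)=V(\mathfrak X).\tag{6}$$
It gives a meaning to $P\nu-b^{-1}\nu$. It commutes with direct images between high models, and
$$e(\nu+y)=e(\nu)+(\psi-b^{-1})y.\tag{7}$$

The defect does not depend on $w$. Indeed, let $w'$ be another choice. By (4) and (5), the first terms of (6) differ by $(ww')^{-1}(\xi_w-\xi_{w'})\nu$. (Exchanging the two factors of $\Delta_*\mathcal O\otimes\Delta_*\mathcal O$ acts on its cohomology by signs, which preserve lattices.) The difference of the two defects, multiplied by $bww'$, is thus
$$\big(b(\xi_w-\xi_{w'})-(b+\xi_{w'})\xi_w+(b+\xi_w)\xi_{w'}\big)\nu=0.$$

**Proposition 2.** *There is a unique lattice current $\mu=\mu(h)$ of $\mathcal O_X$ with $e(\mu)=0$ on all high models. For any test complex $\xi$ supported on $S$, one has in $V(S)$*
$$\psi(\xi\mu)=b^{-1}\,\psi^\ell(\xi)\,\mu.\tag{8}$$

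*Proof.* The operator $\psi-b^{-1}$ is triangular with respect to the dimension of cycles. Its diagonal entries are $\ell^{1-j}-\ell^{-d}$ with $j\le d$, so it is invertible. By (7), the equation $e(\mu)=0$ has a unique solution on each high model. These solutions are compatible by uniqueness.

Multiplication by $P\xi$ turns each virtual lattice in (3) into a class supported above $S^\ell$. The terms involving $M$ then cancel, and (6) becomes
$$\psi^\ell(\xi)\,e(\nu)=\psi(\xi\nu)-\big(w^{-1}+(bw)^{-1}\xi_w\big)\psi^\ell(\xi)\nu=\psi(\xi\nu)-b^{-1}\psi^\ell(\xi)\nu.$$
q.e.d.

**2.5.** Suppose $\ell=3$ and $K$ is arbitrary. The extension $K'$ generated by the cube roots of unity is unramified. Models defined over $\Lambda$ are cofinal over $K'$, and $V(S)$ is the Galois-invariant part of the corresponding group over $K'$.

Conjugating $K'$, or the coefficients, amounts to replacing $\sigma$ by $\sigma^{-1}$. These two permutations are conjugate under a transposition, which fixes the diagonal and preserves $\Omega\otimes\rho$. Since $e$ is independent of $w$, the class $\mu$ is invariant, so it descends to $K$ and to rational coefficients. So does $\psi^3\mathcal E=\frac12\big(3(\mathcal E^{\otimes3})^C-\mathcal E^{\otimes3}\big)$.

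All statements below can be checked after these two extensions, by taking traces. We make them tacitly.

## 3. Secondary characteristic classes

**3.1.** We keep the notation of 2.4, and put $\Psi=\ell^d\psi$ on the groups $V(S)$. Thus $\widetilde D^{p-1,p-1}(X)$ has degree $p$.

**Proposition 3.** *There is a unique way to attach to each test complex $\xi$ on a model, supported on $S$, a class $\widetilde{\mathrm{ch}}(\xi)\in V(S)$, such that:*

i) *it is additive in triangles, is compatible with enlarging $S$, and satisfies $\pi_*\widetilde{\mathrm{ch}}(\pi^*\xi)=\widetilde{\mathrm{ch}}(\xi)$ for maps between models of $X$;*

ii) *if $\mathcal V$ is a vector bundle on a vertical divisor $D$, then*
$$\widetilde{\mathrm{ch}}(\mathcal V)=\mathrm{ch}(\mathcal V)\,\mathrm{Td}(\mathcal O(D))^{-1}[D].\tag{9}$$

*Moreover*
$$\xi\,\mu(h)=\mathrm{Td}(h)\,\widetilde{\mathrm{ch}}(\xi),\tag{10}$$
$$\widetilde{\mathrm{ch}}(\mathcal E\otimes\xi)=\mathrm{ch}(\mathcal E)\,\widetilde{\mathrm{ch}}(\xi),\qquad\Psi\,\widetilde{\mathrm{ch}}(\xi)=\widetilde{\mathrm{ch}}(\psi^\ell\xi).\tag{11}$$

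*Proof.* Blow up the Fitting ideals of the top cohomology sheaf $H$ of $\xi$. Then $H$ is locally $\bigoplus\mathcal O_{D_i}$, for globally defined vertical divisors $0=D_0\le D_1\le\dots\le D_r$. The quotient $I_{D_i}H/I_{D_{i+1}}H$ is a vector bundle on $D_{i+1}-D_i$. Removing $H$ shortens the Tor-amplitude of $\xi$. By induction, the complexes in ii) generate all test complexes on higher models. This gives uniqueness.

For existence, define $\widetilde{\mathrm{ch}}$ by (10). Then i) and the first formula in (11) are clear, and the second follows from (8) and (2). It suffices to check (9) for $\mathcal V=\mathcal O_D$.

The cohomology sheaves of $\mathcal O_D^{\otimes\ell}$ are the $\wedge^i(\mathcal O_D(-D)\otimes\rho)$. By (2) and (11), the class $y=\mathrm{Td}(\mathcal O(D))\,\widetilde{\mathrm{ch}}(\mathcal O_D)$ satisfies $\Psi y=\ell y$. So it has pure dimension $d$. The product of $\mathcal O_D$ with an element of $V(\mathfrak X)$ has no component of dimension $d$, because $\mathcal O_D$ has rank zero. Hence $y=[D]$. q.e.d.

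In particular $\widetilde{\mathrm{ch}}$ does not depend on $h$. On projective models over a discrete valuation ring it is the localized Chern character of [Fu], 18.1, which also satisfies i) and ii).

**3.2.** The *forms* $\widetilde A(X)\subset\widetilde D(X)$ are the currents $\widetilde{\mathrm{ch}}(\xi)$. The *closed forms* $A(X)$ are the $\mathbb Q$-linear combinations of the operators $\mathrm{ch}(\mathcal E)$, acting on the groups $V(S)$ of sufficiently high models. Both spaces are stable under $\Psi$, hence graded.

A *closed current* is a rule $\xi\mapsto T(\xi)\in V(S)$ satisfying Proposition 3 i). A closed form $c$ and a current $\eta$ define closed currents by
$$c(\xi)=c\,\widetilde{\mathrm{ch}}(\xi),\qquad (dd^c\eta)(\xi)=\xi\,\eta.$$
For a proper map put $(f_*T)(\xi)=f_*(T(f^*\xi))$. By (10) we have $dd^c\,\widetilde{\mathrm{ch}}(\xi)=\mathrm{ch}(\xi)$.

A closed form is determined by its closed current. Indeed, let $Z\subset\mathfrak X_0$ be irreducible of codimension $q$, and let $D$ be the exceptional divisor of an open ideal with zero set $Z$. By (9), the class $c_1(\mathcal O(-D))^q[D]$ is $\widetilde{\mathrm{ch}}(\xi)$ for some $\xi$ supported on $D$. Its image in $V(Z)$ is $[Z]\otimes\gamma$ with $\gamma>0$, because $-D$ is relatively ample. So the closed current of $c$ determines $c\,[Z]$.

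Thus $dd^c$ maps $\widetilde A(X)$ to $A(X)$, and $A(X)\oplus\widetilde A(X)$ is a commutative graded ring for the product
$$(c,\omega)(c',\omega')=(cc',\ c\omega'+c'\omega+\omega\,dd^c\omega').$$

**3.3.** Write $\log\mathrm{Td}=\sum t_p\,\mathrm{ch}_p$. For a test complex $\xi$ put
$$u=\sum t_p\,\widetilde{\mathrm{ch}}_p(\xi),\qquad \mathrm{Td}_0(\xi)=\sum_{m\ge1}(dd^cu)^{m-1}u/m!\,.$$
Let $\overline{\mathcal T}$ be a triangle $E'\to E\to E''$ with three metrics, and let $\kappa$ be as in (1). We define
$$\widetilde{\mathrm{ch}}(\overline{\mathcal T})=\widetilde{\mathrm{ch}}(\kappa),\qquad\widetilde{\mathrm{Td}}(\overline{\mathcal T})=\mathrm{Td}(\overline E)\,\mathrm{Td}_0(\kappa).$$
By (1) and (10) these do not depend on the choice of $\kappa$. Similarly, for two metrics on one complex, $\widetilde{\mathrm{Td}}(h,h')=\mathrm{Td}(h')\,\mathrm{Td}_0\langle h:h'\rangle$.

By (11), $\mathrm{Td}_0(\xi)=\widetilde{\mathrm{ch}}(Q\xi)$, where $Q\xi$ is a polynomial without constant term in $\xi,\psi^\ell\xi,\psi^\ell\psi^\ell\xi,\dots$. One polynomial serves in all dimensions below a given bound. For a lattice current $\lambda$ put
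$$\lambda^\xi=\lambda+(Q\xi)\lambda.$$
Writing $\lambda=\mathcal E\mu+\eta$, we see that this depends on $\xi$ only through $\widetilde{\mathrm{ch}}(\xi)$. We have
$$(\lambda^\xi)^{\xi'}=\lambda^{\xi+\xi'},\qquad f_*(\lambda^{f^*\xi})=(f_*\lambda)^\xi.\tag{12}$$

**Lemma 6.** *Let $\mathcal E,\mathcal E'$ be locally free metrics on a bundle of rank $r$. There is a linear map $\phi\mapsto\widetilde\phi$ from symmetric power series in $r$ variables to $\widetilde A(X)$ which commutes with $\Psi$ and satisfies*
$$\widetilde{\phi\chi}=\phi(\mathcal E)\,\widetilde\chi+\widetilde\phi\,\chi(\mathcal E').$$
*It sends the Chern character of a representation $R$ of $GL_r$ to $\widetilde{\mathrm{ch}}\langle R\mathcal E:R\mathcal E'\rangle$, and $\mathrm{Td}^{\pm1}$ to $\mathrm{Td}(\mathcal E')^{\pm1}\,\mathrm{Td}_0(\pm\langle\mathcal E:\mathcal E'\rangle)$.*

*Proof.* The representation ring of $GL_r$ over $\mathbb Z[1/\ell,e^{2\pi i/\ell}]$ is the ring of symmetric Laurent polynomials [Se]. The map
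$$R\mapsto\big(\mathrm{ch}(R\mathcal E'),\ \widetilde{\mathrm{ch}}\langle R\mathcal E:R\mathcal E'\rangle\big)$$
is a ring homomorphism from it to $A(X)\oplus\widetilde A(X)$. It carries $\psi^\ell$ to $\Psi$, by (11) and the filtration used in Lemma 4. It sends the augmentation ideal into positive degrees. So it extends to a graded homomorphism on the completed ring, and $\widetilde\phi$ is its second component. q.e.d.

**3.4. Proposition 4.** *For two locally free metrics on $TX$,*
$$\mu(h)=\mu(h')+\widetilde{\mathrm{Td}}(h,h')=\mu(h')^{\langle h:h'\rangle}.\tag{13}$$

*Proof.* Use primes for objects attached to $h'$, and put $\beta=\langle b:b'\rangle$. We can take $\xi'_w=\xi_w+\beta$. Then (6) gives
$$e(\nu)-e'(\nu)=(bb'w)^{-1}(\beta\xi_w+b\beta)\nu=(bb')^{-1}\beta\nu.$$
By (10), $e(\mu')=(bb')^{-1}\,\widetilde b\,\mathrm{Td}'$. On the other hand, Lemma 6 applied to (2) gives
$$\psi\,\widetilde{\mathrm{Td}}=b^{-1}\,\widetilde{\mathrm{Td}}-(bb')^{-1}\,\widetilde b\,\mathrm{Td}'.$$
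So $e(\mu'+\widetilde{\mathrm{Td}})=0$ by (7). q.e.d.

We use (13) to define $\mu(h)$ for an arbitrary metric $h$ on $TX$. Formulae (10) and (13) remain true.

**3.5. Proposition 5.** *Let $\mathfrak X$ be a model regularly embedded in a smooth formal scheme $\mathfrak P$, with conormal bundle $\mathcal N$. Let $T\mathfrak X=[T\mathfrak P|_{\mathfrak X}\to\mathcal N^\vee]$. Then the component of $\mu(T\mathfrak X)$ on $\mathfrak X$ is $\mathcal O_{\mathfrak X}$.*

*Proof.* By Lemma 2, on some model $p:\mathfrak X'\to\mathfrak X$ the conormal sequence of $X$ extends to an exact sequence of bundles
$$0\to\mathcal N'\to p^*\Omega_{\mathfrak P}\to\Omega\to0.$$
Let $h$ be dual to $\Omega$ and $\mu=\mu(h)$. We may take $\mathfrak X'$ high. Put $n=b(\mathcal N)$, $n'=b(\mathcal N')$ and $\beta=\langle n:n'\rangle$.

Let $w'$ be the restriction to $\mathfrak X^\ell$ of the structure sheaf of the diagonal of $\mathfrak P^\ell$. It is elliptic and acts on $V(\mathfrak X')$ as $bn'$. By the Koszul resolution, its cohomology sheaves are the $\Delta_*\wedge^i(\mathcal N\otimes\rho)$.

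On the generic fiber, the truncations of $w'$ induce a filtration on the cohomology $\wedge^\bullet(\Omega_{\mathfrak P}\otimes\rho)$ of $\Delta^*w'$. The Koszul complex in coordinates adapted to $X$ shows that it is the filtration defined by the conormal sequence. Hence
$$w\,\Delta_*(n\mu)-w'\Delta_*\mu=(\xi_wn+b\beta)\mu.$$
Apply (4) to $(w,\Delta_*\mu)$ and $(w',\Delta_*(n\mu))$. Since $e(\mu)=0$, we find
$$\{P\mu-\Delta_*(n\mu)/w'\}=(ww')^{-1}(\xi_wn'-\xi_wn-b\beta)\mu=-w'^{-1}\beta\mu.$$
As $w'$ is defined on $\mathfrak X'^\ell$, this means $w'P\mu-\Delta_*(n\mu)=-\beta\mu$.

Push this down to $\mathfrak X$, and write $p_*\mu=\mathcal O_{\mathfrak X}-y$. Since $w'=\Delta_*n$ as virtual lattices on $\mathfrak X^\ell$, we get
$$(w'\psi-n)y=p_*\big(\widetilde n\,\mathrm{Td}(h)\big).$$
Now $\widetilde{\mathrm{Td}}(T\mathfrak X,h)$ is the product of $\mathrm{Td}(T\mathfrak P)$ with the secondary class of $\mathrm{Td}^{-1}$ for $(\mathcal N^\vee,\mathcal N'^\vee)$. By (2) and Lemma 6, its component on $\mathfrak X$ satisfies the same equation as $y$. The operator $w'\psi-n$ is triangular, with diagonal entries $\ell^{\mathrm{rk}\,\mathcal N}(\ell^{d+1-j}-1)\ne0$. So the two solutions agree, and we conclude by (13). q.e.d.

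## 4. Arithmetic Chow groups

**4.1.** In this section $X$ is a smooth projective variety. Completions of flat projective $\Lambda$-schemes $\mathcal X$ are cofinal among its models.

As in [Gu], an effective Cartier divisor $D$ on a flat integral projective $\Lambda$-scheme has a cycle $[D]$. Its horizontal part is the usual cycle of $D_K$. Its vertical multiplicities, in $\Gamma$, are those given by Proposition 1 for $\mathcal O_D$ near the generic points of the special fiber.

Let $W\subset X$ be integral and $\phi\in K(W)^*$. Let $\mathcal W\subset\mathcal X\times\mathbb P^1$ be the closure of the graph of $\phi$, with fibers $D_0$ and $D_\infty$. Let $\mathrm{div}(\phi)$ be the image of $[D_0]-[D_\infty]$ in $\mathcal X$. We define
$$\mathrm{CH}_j(\mathcal X)=\frac{Z_j(X)_{\mathbb Q}\oplus(\mathrm{CH}_{j+1}(\mathcal X_0)\otimes\Gamma)}{\langle\mathrm{div}(\phi):\dim W=j+1\rangle},\qquad\check{\mathrm{CH}}{}^p(X)=\varprojlim\mathrm{CH}_{d-p}(\mathcal X).$$
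For discrete $v$ these are the usual Chow groups and the groups of [GS], (3), with rational coefficients. Let $a:\widetilde D(X)\to\check{\mathrm{CH}}(X)$ be the obvious map. Let $G(\mathcal X)$ be the Grothendieck group of coherent sheaves, tensored with $\mathbb Q$. Every virtual lattice has a class in it.

**Proposition 6.**

i) *There is an isomorphism $G(\mathcal X)\simeq\mathrm{CH}_*(\mathcal X)$, compatible with direct images and with the maps from $V(\mathcal X)$, under which vector bundles act by their Chern characters.*

ii) *On models carrying $h$, the class of $\mu(h)$ is $\mathrm{Td}(h)\,[\mathcal X]$.*

**4.2.** The localization theorem of 2.1 holds for $G(\mathcal W)$ when $\mathcal W$ is a finitely presented projective $\Lambda$-scheme with an action of $C$. Indeed, embed $\mathcal W$ equivariantly in a projective space $\mathbb P$. The class of $\mathcal O_{\mathbb P^C}$ is a unit in the localized equivariant $K_0$ of $\mathbb P$, by [Th] over $\mathbb Z[1/\ell,e^{2\pi i/\ell}]$. Multiplication by it factors through $\mathcal W^C$, which gives the claim.

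Hence $\psi[\mathcal F]=[P\mathcal F]$ defines an endomorphism of $G(\mathcal S)$ for each finitely presented closed subscheme $\mathcal S$ of a flat projective scheme. It commutes with direct images, and $\psi(\mathcal Ex)=\psi^\ell(\mathcal E)\psi(x)$, with supports.

By Lemma 4 and its proof, $\psi$ acts by $\ell^{-j}$ on $\mathrm{CH}_{j+1}(\mathcal S_0)\otimes\Gamma$ and on $\mathrm{CH}_j(\mathcal S_K)_{\mathbb Q}$. So $G(\mathcal S)$ is the sum of the generalized eigenspaces $G_j(\mathcal S)$ "of weight $j$", and there are exact sequences
$$\mathrm{CH}_{j+1}(\mathcal S_0)\otimes\Gamma\to G_j(\mathcal S)\to\mathrm{CH}_j(\mathcal S_K)_{\mathbb Q}\to0.$$
If $Z$ is integral of dimension $j$, with closure $\overline Z$, its class lifts uniquely to $[\overline Z]\in G_j(\overline Z)$. Cycles therefore map onto $G_j$, compatibly with direct images. Comparing multiplicities shows that the top weight component of $\mathcal O_D$ is $[D]$.

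To find the relations, let $G^{\le m}$ be the group of sheaves whose generic support has dimension $\le m$. Thus $G^{\le-1}=V(\mathcal X)$. Quillen's localization theorem [Q] gives
$$\bigoplus_{\dim W=m+1}K(W)^*\otimes\mathbb Q\xrightarrow{\ \partial\ }G^{\le m}\to G^{\le m+1}\to Z_{m+1}(X)_{\mathbb Q}\to0.$$
Here $\partial\phi$ is the image of $\epsilon\cdot\mathcal O_{\mathcal W}$, where $\epsilon=\mathcal O_0-\mathcal O_\infty$ on $\mathbb P^1$.

Since $\psi^\ell\epsilon=\ell\epsilon$ with supports, $\epsilon$ lowers weights by one. It acts by zero on $G^{\le m}(\mathcal W)$, from which $\mathcal O_{\mathcal W}-[\mathcal W]$ comes. So $\partial\phi$ has pure weight $m$ and equals $\mathrm{div}(\phi)$. Taking weight $j$ in these sequences gives $G_j(\mathcal X)=\mathrm{CH}_j(\mathcal X)$.

For a line bundle $L$, the nilpotent operator $\log L$ lowers weights by one. If $D$ is the divisor of a section of $L$ on $\overline Z$, the equality $(1-L^{-1})\mathcal O_{\overline Z}=\mathcal O_D$ gives $(\log L)[\overline Z]=[D]$. So $\log L=c_1(L)$, and i) follows by the splitting principle.

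For ii), we may assume that $h$ is locally free. Elliptic complexes act invertibly on the localized groups $G$, so each term of (3) has a class there. Thus $e(\mu)=0$ gives $\psi[\mu]=b^{-1}[\mu]$. By (2), $\mathrm{Td}^{-1}[\mu]$ has weight $d$, so it equals $[\mathcal X]$. By (10) we deduce
$$a(\widetilde{\mathrm{ch}}\,\xi)=\mathrm{ch}(\xi)[\mathcal X].\tag{14}$$
The case of an arbitrary $h$ follows from (13) and (14). q.e.d.

## 5. Direct images

**5.1.** Let $X$ be a manifold. The group $\check K_0(X)$ is generated by pairs $(\overline E,\eta)$, where $\overline E$ is an object of $D^b(X)$ with a metric $\mathcal E$ and $\eta\in\widetilde D(X)$. For each metrized triangle we impose
$$(\overline E{}',\eta')+(\overline E{}'',\eta'')=\big(\overline E,\ \eta'+\eta''+\widetilde{\mathrm{ch}}(\overline{\mathcal T})\big).$$
On projective varieties vector bundles suffice, as in [GS]. The pairs with $\eta\in\widetilde A(X)$ generate a subgroup $\widehat K_0(X)$, and $\check K_0(X)/\widehat K_0(X)=\widetilde D(X)/\widetilde A(X)$.

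Put $\alpha(\eta)=(0,\eta)$. For $x=(\overline E,\eta)$, a form $\omega$ and a metrized complex $\overline F$, put
$$\mathrm{ch}(x)=\mathrm{ch}(\overline E)+dd^c\eta,\qquad \mathrm{ch}(x)\,\omega=\mathrm{ch}(\overline E)\,\omega+(dd^c\omega)\,\eta,\qquad x\overline F=(\overline E\otimes\overline F,\ \mathrm{ch}(\overline F)\eta).$$
When $X$ is projective, $\check{\mathrm{ch}}(x)=\mathrm{ch}(\mathcal E)[\mathcal X]+a(\eta)$ is well defined in $\check{\mathrm{CH}}(X)$ by (14). We write $\widehat{\mathrm{Td}}$ for the Todd class acting on this group.

Let $\check G_0(X)$ be generated by pairs $(F,\lambda)$, with $\lambda$ a lattice current of $F$, modulo additivity in triangles. It is covariant for proper maps. Suppose $\mu=\mu(h)^\kappa$. By (10) there is an invertible closed form $t$ with $\xi\mu=t\,\widetilde{\mathrm{ch}}(\xi)$ for all $\xi$. By (1), we can define
$$\mathrm{PD}_\mu:\check K_0(X)\to\check G_0(X),\qquad(\overline E,\eta)\mapsto(E,\ \mathcal E\mu+t\eta).$$
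This is an isomorphism: its inverse is obtained by choosing metrics, by Lemma 2. Directly from the definitions,
$$\xi\,\mathrm{PD}_\mu(x)=t\,\mathrm{ch}(x)(\xi),\qquad\mathrm{PD}_{\mu^\xi}(x)=\mathrm{PD}_\mu(x)^\xi.\tag{15}$$

**5.2.** Let $f:X\to Y$ be a proper morphism of manifolds and $h_f$ a metric on $Tf=[TX\to f^*TY]$. Choose metrics $h_X$ on $TX$ and $h_Y$ on $TY$. Let $\kappa_f$ be the test complex (1) of the triangle $Tf\to TX\to f^*TY$. Put
$$\mu_X=\mu(h_X)^{\kappa_f},\qquad\mu_Y=\mu(h_Y).$$
The closed form $t$ attached to $\mu_X$ is $\mathrm{Td}(h_f)\,\mathrm{Td}(f^*h_Y)$.

Given metrics $\mathcal E$ on $E$ and $\mathcal G$ on $Rf_*E$, we define the *analytic torsion* by
$$\theta=\mathrm{Td}(h_Y)^{-1}\big(f_*(\mathcal E\mu_X)-\mathcal G\mu_Y\big)\in\widetilde D(Y).\tag{16}$$
By (12) and (13), $\mu_X$ does not depend on $h_X$. Changing $h_Y$ replaces $(\mu_X,\mu_Y)$ by $(\mu_X^{f^*\xi},\mu_Y^\xi)$ for some $\xi$. By (12), this leaves $\theta$ unchanged.

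**Proposition 7.** *Suppose $v$ is discrete. Let $f:\mathcal X\to\mathcal Y$ be a map of regular projective models, let $\mathcal E$ be a bundle on $\mathcal X$, and take for $h_f$ the tangent complex of this map and $\mathcal G=Rf_*\mathcal E$. Let $f':\mathcal X'\to\mathcal Y'$ be another such map, lying above $f$ via $\pi:\mathcal X'\to\mathcal X$ and $p:\mathcal Y'\to\mathcal Y$. Let $\mathcal K$ be the cone of $p^*\mathcal G\to Rf'_*\pi^*\mathcal E$. Then*
$$\theta_{\mathcal Y'}=\widetilde{\mathrm{ch}}(\mathcal K)\,\mathrm{Td}(Tp)+\mathrm{ch}(\mathcal G)\,\mathrm{Td}_0(Tp)-f'_*\big(\mathrm{ch}(\mathcal E)\,\mathrm{Td}(h_f)\,\mathrm{Td}_0(T\pi)\big).$$

This is formula (50) of [GS]. So $\theta$ is the current of Gillet and Soulé whenever their hypotheses hold.

*Proof.* Take $h_X=T\mathcal X$ and $h_Y=T\mathcal Y$, so that $\kappa_f=0$. By Proposition 5 and (13), the components of $\mu_X$ and $\mu_Y$ are
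$$\mathcal O_{\mathcal X'}-\mathrm{Td}(T\mathcal X)\,\mathrm{Td}_0(T\pi)\qquad\text{and}\qquad\mathcal O_{\mathcal Y'}-\mathrm{Td}(T\mathcal Y)\,\mathrm{Td}_0(Tp).$$
By Proposition 5 and (10), $[\mathcal K]=\mathrm{Td}(T\mathcal Y')\,\widetilde{\mathrm{ch}}(\mathcal K)$. Substitute in (16). q.e.d.

**5.3. Theorem 1.** *Let $K$ be any complete, non-trivially valued non-archimedean field. Let $f:X\to Y$ be a proper morphism of manifolds over $K$, with a metric $h_f$ on $Tf$. There is a unique homomorphism $f_*:\check K_0(X)\to\check K_0(Y)$ such that:*

i) $f_*\alpha(\eta)=\alpha\big(f_*(\mathrm{Td}(\overline{Tf})\,\eta)\big)$;

ii) $f_*(\overline E,0)=(\overline{Rf_*E},\theta)$ *for all metrics on $E$ and $Rf_*E$.*

*It has the following properties.*

iii) *If $f'_*$ is defined by another metric $h'_f$, then*
$$f_*(x)-f'_*(x)=\alpha\big(f_*(\mathrm{ch}(x)\,\widetilde{\mathrm{Td}}(h_f,h'_f))\big).$$

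iv) *For any metrized complex $\overline F$ on $Y$, one has $f_*(x\,f^*\overline F)=f_*(x)\,\overline F$.*

v) *Let $g:Y\to Z$ be proper, choose metrics on $Tg$ and $T(gf)$, and let $\overline{\mathcal T}$ be the triangle $Tf\to T(gf)\to f^*Tg$. Then*
$$g_*f_*(x)-(gf)_*(x)=\alpha\big((gf)_*(\mathrm{ch}(x)\,\widetilde{\mathrm{Td}}(\overline{\mathcal T}))\big).$$

vi) *One has the equality of closed currents*
$$\mathrm{ch}(f_*x)=f_*\big(\mathrm{ch}(x)\,\mathrm{Td}(\overline{Tf})\big).\tag{17}$$
*If $X$ and $Y$ are projective, then in $\check{\mathrm{CH}}(Y)$*
$$\check{\mathrm{ch}}(f_*x)=f_*\big(\check{\mathrm{ch}}(x)\,\widehat{\mathrm{Td}}(\overline{Tf})\big).\tag{18}$$

**5.4.** Uniqueness is clear. For existence, put
$$f_*=\mathrm{PD}_{\mu_Y}^{-1}\circ f_*\circ\mathrm{PD}_{\mu_X}.$$
Then ii) is (16), while i) and iv) are the projection formula for virtual lattices. By (12) and (15), the pair $(\mu_X^{f^*\xi},\mu_Y^\xi)$ defines the same map.

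In iii) we have $\mu_X=(\mu'_X)^{\langle h_f:h'_f\rangle}$, and the formula follows from (15).

In v), the map $g_*f_*$ is computed with $\mu(h_X)^{\kappa_f+f^*\kappa_g}$, and $(gf)_*$ with $\mu(h_X)^{\kappa_{gf}}$. By (15) it suffices to show that
$$\widetilde{\mathrm{ch}}(\kappa_f+f^*\kappa_g-\kappa_{gf})=\widetilde{\mathrm{ch}}(\overline{\mathcal T}).$$
The difference of the two sides does not depend on the six metrics, since each occurs twice with opposite signs. Choose $h_X,h_Y,h_Z$ so that the differentials of $f$ and $g$ extend to the lattices, and metrize the tangent complexes by the shifted cones. All four triangles then extend to a model, and both sides vanish.

To get (17), multiply $\mathrm{PD}_{\mu_Y}(f_*x)=f_*\mathrm{PD}_{\mu_X}(x)$ by a test complex on $Y$ and use (15). To get (18), take the classes of both sides in $\varprojlim G(\mathcal Y)$. By Proposition 6 and (14), they are
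$$\widehat{\mathrm{Td}}(h_Y)\,\check{\mathrm{ch}}(f_*x)\qquad\text{and}\qquad f_*\big(\widehat{\mathrm{Td}}(h_f)\,\widehat{\mathrm{Td}}(f^*h_Y)\,\check{\mathrm{ch}}(x)\big).$$
This proves Theorem 1.

Evaluating (17) on $\xi=\mathcal O/a$ gives the following.

**Corollary.** *For any map of models $\mathfrak X\to\mathfrak Y$ carrying the three metrics, one has in $\mathrm{CH}_*(\mathfrak Y_0)_{\mathbb Q}$*
$$\mathrm{ch}(\mathcal G)\,[\mathfrak Y_0]=f_*\big(\mathrm{ch}(\mathcal E)\,\mathrm{Td}(h_f)\,[\mathfrak X_0]\big).$$

**5.5. Theorem 2.** *In the situation of Theorem 1, $f_*$ maps $\widehat K_0(X)$ into $\widehat K_0(Y)$ if and only if $f$ is flat.*

Take $h_X$ and $h_Y$ locally free, and from now on write $\mu_X=\mu(h_X)$. By 5.1, the condition on $f_*$ means that
$$f_*(\mathcal E\mu_X)-\mathcal G\mu_Y\in\widetilde A(Y)\tag{19}$$
for all metrized complexes. The choice of the metric $\mathcal G$ does not matter. When $\mathcal E$ runs over vertical complexes, (19) says that $f_*$ sends forms to forms.

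**5.6.** Assume $f$ is flat. Let $w$ and $w_Y$ be as in Lemma 5 for $X$ and $Y$. Let $Z$ be the $\ell$-th fiber power of $X$ over $Y$. By flatness, $w'=(f^\ell)^*w_Y$ is an elliptic metric on $\mathcal O_Z$. Let $\mathfrak W^0$ carry $w$ and $w'$, and let $\mathfrak Z^0$ be the closure of $Z$ in it.

By 1.1 c), choose a flat map of high models $\mathfrak X\to\mathfrak Y$ such that $\mathfrak X$ carries $\mathcal E$ and maps to $\mathfrak Z^0$. Let $\mathfrak Z_1$ be its fiber power, and $s:\mathfrak Z\to\mathfrak Z_1$ the join of $\mathfrak Z_1$ and $\mathfrak Z^0$. After a further blow-up of $\mathfrak Y$, we can assume that $\mathfrak Z$ is flat over $\mathfrak Y$.

Let $\mathfrak Y'$ run over the models above $\mathfrak Y$, and denote base change by primes. Put $\nu=f^*\mu_Y$ on $\mathfrak X'$. The complex $\mathcal G=Rf_*\mathcal E$ is perfect and $f_*(\mathcal E\nu)=\mathcal G\mu_Y$.

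Call a compatible family $z\in V(\mathfrak X')$ *regular* if $f_*(cz)$ is a form for every closed form $c$ defined on $\mathfrak X$. To prove (19), it suffices to show that $\mu_X-\nu$ is regular. Regular families form a graded module over these closed forms, so they are stable under $(\psi-b^{-1})^{-1}$. By (7), it suffices to show that $e(\nu)$ is regular.

We use the following source of regular families. Let $\kappa$ be an equivariant, vertical, relatively perfect complex on $\mathfrak X$, $\mathfrak Z$ or $\mathfrak Z_1$. Then the image of $\kappa\mu_Y$ in $U(\mathfrak Z'_1)=V(\mathfrak X')$ is regular.

Indeed, $\Psi$ is bijective on closed forms defined on $\mathfrak X$, so $c$ is a combination of operators $P\mathcal F$ with $\mathcal F$ perfect on $\mathfrak X$. The direct image of $P\mathcal F\otimes\kappa$ on $\mathfrak Y$ is an equivariant test complex $\xi$, whose formation commutes with base change. The direct image of $P\mathcal F\,\kappa\mu_Y$ is then $\mathrm{tr}(\xi)\mu_Y$, which is a form by (10). We may also multiply $\kappa\mu_Y$ by the inverse of a fixed elliptic complex, since this inverse acts as a polynomial in the complex, independent of $\mathfrak Y'$.

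In particular the last term of (6) is regular. We treat the first term in three steps.

First, by (4),
$$\{P\nu-\Delta_*\nu/w\}-\{P\nu-\mathcal O_{\mathfrak Z}\mu_Y/w'\}=(ww')^{-1}\big(w|_{\mathfrak Z}\,\mu_Y-(\Delta_*\Delta^*w')\,\mu_Y\big).$$
The complexes $w|_{\mathfrak Z}$ and $\Delta_*\Delta^*w'$ on $\mathfrak Z$ are relatively perfect. Their generic fibers have the same cohomology sheaves $\Delta_*f^*\wedge^i(\Omega_Y\otimes\rho)$. These have relatively perfect lattices, because $\mathfrak X$ is flat over $\mathfrak Y$. By Lemma 3 the right side is regular.

Second, replacing $\mathcal O_{\mathfrak Z}$ by $\mathcal O_{\mathfrak Z_1}$ changes the second brace by $w'^{-1}\langle Rs_*\mathcal O_{\mathfrak Z}:\mathcal O_{\mathfrak Z_1}\rangle\mu_Y$, which is regular.

Third, flat base change and the equation $e(\mu_Y)=0$ give
$$\{P\nu-\mathcal O_{\mathfrak Z_1}\mu_Y/w'\}=(f^\ell)^*\{P\mu_Y-\Delta_*\mu_Y/w_Y\}=(f^\ell)^*\Delta_*\big((b_Yw_Y)^{-1}\xi_{w_Y}\mu_Y\big).$$
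This is the inverse image of $(b_Yw_Y)^{-1}\xi_{w_Y}\mu_Y$ on $\mathfrak Z'_1$, so it is regular. This proves (19).

**5.7.** Conversely, assume (19). We may suppose that $X$ and $Y$ are connected, of dimensions $d$ and $n$. Fix a point $x$ of $X$ and put $y=f(x)$. We first show that $f$ is onto.

If it is not, $f(X)$ is an analytic subset of dimension $<n$. On some model of $Y$, blow up an open ideal whose zero set is the specialization of $y$. The exceptional divisor $D$ has proper support. Choose a model of $X$ carrying $f^*D$, and let $\overline x$ be the closure of $x$ in it.

Let $\mathcal E$ be the metric on $\mathcal O_x$ deduced from $\mathcal O_{\overline x}$ by Lemma 2. On this model, $\mathcal E\mu_X-\mathcal O_{\overline x}$ is supported at one closed point, so it is killed by $\mathcal O_{mf^*D}$. Hence
$$\deg\big(\mathcal O_{mD}\,f_*(\mathcal E\mu_X)\big)=m\gamma,\qquad\gamma>0.\tag{20}$$

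By (19) there is a closed form $c$, defined on a model $\mathfrak Y$ carrying $D$, such that $\xi f_*(\mathcal E\mu_X)=c\,\widetilde{\mathrm{ch}}(\xi)$ for all $\xi$. Let $I$ be the ideal of the closure of $f(X)$ in $\mathfrak Y$, and let $D_1$ be the exceptional divisor of $I+I_D$. Since $f^*D_1=f^*D$, formula (20) holds for $D_1$.

By (9), the coefficient of $m$ on its left side is then $\deg(c\,[D_1])$. This is zero, because $D_1$ maps to a subset of $\mathfrak Y_0$ of dimension $<n$. We have a contradiction.

**5.8.** So $f$ is onto, and therefore flat outside a nowhere dense analytic subset. We now show that $f$ is open at $x$.

Let $\mathfrak X\to\mathfrak Y^0$ be any map of models, and $x_0$ the specialization of $x$. Let $\mathfrak X^1$ be the blow-up of an open ideal with zero set $x_0$, with exceptional divisor $D$. Consider the form
$$\omega=c_1(\mathcal O(-D))^{d-n}[D].$$
For a model $\mathfrak Y'$ above $\mathfrak Y^0$, let $\mathfrak X'$ be the closure of the graph of $f$ in $\mathfrak X^1\times\mathfrak Y'$, and $D'$ the inverse image of $D$. Since $-D$ is ample on $|D|$, the cycle $(f_*\omega)_{\mathfrak Y'}$ is effective. Its support is the union of the components of $\mathfrak Y'_0$ contained in $f(|D'|)$.

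By hypothesis $f_*\omega$ is a form of type $(0,0)$. By (9), a positive multiple of it is $[B]-[B_-]$ for two vertical divisors on a model $\mathfrak Y$ above $\mathfrak Y^0$. After a blow-up we can take them disjoint, and then $B_-=0$. Thus, on every $\mathfrak Y'$ above $\mathfrak Y$,
$$\text{the inverse image of }|B|\text{ is the union of the components of }\mathfrak Y'_0\text{ contained in }f(|D'|).\tag{21}$$

For $\mathfrak Y'=\mathfrak Y$ we have $f(|D'|)\subset|B|$. Indeed, each component of $|D'|$ contains a non-empty open formal subscheme on whose generic fiber $f$ is flat. By 1.1 c), its strict transform is flat over some higher model, so it has open image there, and (21) applies. In particular $y$ specializes into $|B|$.

Let $y'$ be any point which specializes into $|B|$. We claim that some point of $f^{-1}(y')$ specializes to $x_0$. Otherwise, if $I$ is the ideal of the closure of $y'$ in $\mathfrak Y^0$, then $I\mathcal O_{\mathfrak X}$ contains some non-zero $a\in\Lambda$ near $x_0$. Take $\mathfrak Y'$ above $\mathfrak Y$ and above the blow-up of $I+(a\varpi)$, where $0\ne\varpi\in\mathfrak m$. At the specialization of $y'$ we have $I\subset(a\varpi)$. By (21) this specialization is the image of a point of $|D'|$. At that point $a\in(a\varpi)$, which is absurd.

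As $\mathfrak X$ varies, the sets of points specializing to $x_0$ form a basis of neighborhoods of $x$. So $f$ is open.

Finally, let $t_1,\dots,t_n$ be local parameters at $y$, and let $Y_i$ be the zero set of $t_1,\dots,t_i$ near $y$. The map $f^{-1}(Y_i)\to Y_i$ is open, so $t_{i+1}$ vanishes identically on no component of $f^{-1}(Y_i)$. Hence $f^{-1}(y)$ has dimension $d-n$. Since $X$ and $Y$ are regular, $f$ is flat. Theorem 2 is proved.
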